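\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pr}[1]{\langle #1\rangle}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\lcm}{lcm}

\title{Quadratic points on modular curves of composite level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Najman and Vukorepa completed the description of the quadratic points on the bielliptic curves $X_0(n)$. On each of their twelve curves, a quadratic point that is neither a cusp nor a CM point can occur only if $n$ is prime, and then it lies over a rational point of $X_0^+(n)$.

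We prove the same statement for all sufficiently large levels, and for all multiples of the twelve levels. In particular, the quadratic isogenies conjecture holds for composite levels. We also show that for large $N$ a non-cuspidal non-CM point of bounded degree on $X_0(N)$ has degree at least the number of cusps. The main tools are an asymptotic formula for the N\'eron--Tate pairing of points of bounded degree and the vanishing of central $L$-values.
\end{abstract}

\maketitle

\section{Introduction}

Torsion points and isogenies of elliptic curves over number fields of degree $d$ are governed by the points of degree at most $d$ on $X_1(N)$ and $X_0(N)$. For torsion, Merel \cite{Merel} bounded $N$ in terms of $d$. For isogenies, the case $d=1$ was settled by Mazur \cite{Mazur} and Kenku. Already for $d=2$, curves with complex multiplication give points on infinitely many $X_0(N)$. We call a point \emph{special} if it is a cusp or a CM point. The \emph{quadratic isogenies conjecture} \cite[Conjecture 1.1]{AKMNOV} predicts that for large $N$ all quadratic points on $X_0(N)$ are special.

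Most of what is known concerns one level at a time. Bruin and Najman \cite{BN}, Ozman and Siksek \cite{OS} and Box \cite{Box} dealt with the curves of genus $2$ to $5$. Najman and Vukorepa \cite{NV} treated the remaining bielliptic curves, whose levels form the set
\[
\mathcal N=\{60,62,69,79,83,89,92,94,95,101,119,131\}.
\]
They showed that a non-special quadratic point on one of these has prime level $n$ and lies over $X_0^+(n)(\Q)$. Later work reached all curves of genus at most $8$ \cite{AKMNOV} and all $N\leq 100$ \cite{NN}.

For varying $N$, Momose \cite{Momose} and Bilu, Parent and Rebolledo \cite{BPR} handled the quadratic points lying over $X_0^+(N)(\Q)$ for large families of composite $N$. For the other quadratic points, at prime level $p$, Parent \cite{Parent} proved the height bound $O(p^5\log p)$ under a conjecture of Brumer.

We show that the conclusion of Najman and Vukorepa holds at every large level.

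\begin{thm}\label{thm:main}
There is a constant $N_0$ with the following property. If $N>N_0$ and $x$ is a non-special quadratic point on $X_0(N)$, then $N$ is prime and $x$ lies over a rational point of $X_0^+(N)$. In particular, for every composite $N>N_0$, all quadratic points on $X_0(N)$ are cusps or CM points.
\end{thm}

What singles out the primes is that $X_0(p)$ has only two cusps.

\begin{thm}\label{thm:degree}
For every $d$ there is a constant $N_0(d)$ with the following property. Let $N>N_0(d)$ and let $x$ be a non-special point of degree at most $d$ on $X_0(N)$. Then $\deg x$ is divisible by the number of cusps of $X_0(N')$ for some non-square multiple $N'$ of $N$. In particular, $\deg x$ is even and is at least the number of cusps of $X_0(N)$.
\end{thm}

For the covers of the curves in \cite{NV} we need no condition on the size of $N$.

\begin{thm}\label{thm:exact}
Let $n\in\mathcal N\cup\{53,61\}$ and let $N>n$ be any multiple of $n$. Then all quadratic points on $X_0(N)$ are cusps or CM points.
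\end{thm}

We do not prove the full conjecture, and we have not computed $N_0$. By Theorem \ref{thm:main}, what remains is exactly Elkies's conjecture \cite{Elkies} that $X_0^+(p)(\Q)$ consists of special points for large primes $p$. Turcas \cite{Turcas} has recently deduced uniform bounds for isogenies of non-CM curves from the Bombieri--Lang conjecture. He also reports \cite[\S1.4]{Turcas} that on 7 December 2026 Alp\"oge announced, without including proofs, both that conjecture and the bound $2^{2^{2^{20}}}d^4$ in Serre's uniformity question. Once established, those claims would supersede Theorems \ref{thm:main} and \ref{thm:degree}, but not Theorem \ref{thm:exact}. Our proofs are unconditional and do not use them.

There are two methods. The first gives Theorems \ref{thm:main} and \ref{thm:degree}. In Sections \ref{sec:green} and \ref{sec:pairing} we show that Galois orbits of bounded size are almost orthogonal for the N\'eron--Tate pairing. One inequality is a uniform form of Mumford's gap principle \cite{Mumford}. The other comes from an auxiliary polynomial, in the spirit of Bombieri's global relations \cite{Bombieri} and of the gcd bounds of \cite{BCZ}. In Section \ref{sec:hecke} the vanishing of central $L$-values then forces isogenies between Galois conjugates, which we analyse in Section \ref{sec:large}. Mumford's principle was combined with the winding quotient in \cite{Parent}, and the use of isogeny estimates as a lower bound for heights follows Bilu and Parent \cite{BP}.

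The second method, in Section \ref{sec:exact}, gives Theorem \ref{thm:exact}. It applies Mazur's formal immersion argument to $\Q$-curves, as in \cite{Ellenberg,HKL}, and reduces the problem to the integral points on seven elliptic curves.

\section{Isogenies and heights}

Elliptic curves are taken up to isomorphism over $\Qbar$. We write $\psi(N)$ for the degree of $j\colon X_0(N)\to\mathbb P^1$ and $\nu(N)$ for the number of cusps. Note that $\nu(N)/\psi(N)\to0$.

For isogenous non-CM curves, let $\delta(E,E')$ be the degree of the cyclic isogeny $E\to E'$, which is unique up to sign. A non-special point $x=(E,C)$ is determined by $E$ and $E/C$. If $y=(E',C')$ is another, let $\delta(x,y)$ be the least degree of an isogeny $E\to E'$ mapping $C$ into $C'$, or $\infty$ if there is none. The condition says that the induced quasi-isogeny $E/C\to E'/C'$ is an isogeny, so
\begin{equation}\label{eq:delta}
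\delta(x,y)=\lcm\bigl(\delta(E,E'),\,\delta(E/C,E'/C')\bigr).
\end{equation}
In particular $\delta(x,y)=1$ only if $x=y$, and $\delta(x,w_Nx)=N$.

Let $h(x)$ be the absolute logarithmic Weil height of $j(x)$, with $h=0$ at the cusps. By the isogeny estimate of Masser and W\"ustholz \cite{MW}, a non-special point of degree at most $d$ on $X_0(N)$ satisfies
\begin{equation}\label{eq:MW}
N\ll_d\max(1,h(x))^4 .
\end{equation}
Thus $\log N=o(h(x))$ as $N\to\infty$. An isogeny of degree $n$ changes the height of the $j$-invariant by at most $10+12\log n$ \cite[Theorem 1.1]{Pazuki}.

A sum $\sum_v$ runs over the places of a large enough number field, with weights adding up to $1$ above each place of $\Q$. The absolute values extend the usual ones on $\Q$. We identify a point $x$ with the class of $x-\infty$ in $J_0(N)(\Qbar)\otimes\R$, and write $\pr{\ ,\ }$ for the N\'eron--Tate pairing. By the Manin--Drinfeld theorem the cusps, and hence the fibres of $j$, have class zero.

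\section{Green functions on $X_0(N)$}\label{sec:green}

At finite places we work on the Berkovich curve over $\C_v$. On the $j$-line take the uniform probability measure on $|j|=1$ if $v$ is infinite, and the Dirac mass at the Gauss point if $v$ is finite. Let $\mu_v$ be its pullback to $X_0(N)$, divided by $\psi(N)$.

Let $g_v=g_v^N$ be the Green function of $\mu_v$ (see \cite{Thuillier,Zhang}), extended bilinearly to divisors. It is symmetric. The function $g_v(\cdot,y)$ has mean zero, has a singularity $-\log|z|$ at $y$, and is harmonic away from $y$ and the support of $\mu_v$. We use the standard identities
\[
g_v(x,\dv f)=\int\log|f|\,d\mu_v-\log|f(x)|,\qquad g^N_v(x,\pi^*b)=g_v^{N'}(\pi x,b),
\]
where $\pi\colon X_0(N)\to X_0(N')$ is the natural map. We also use N\'eron's formula $\sum_vg_v(D,D')=-\pr{D,D'}$ for divisors of degree zero with disjoint supports. We have $g^1_v(a,b)=\log^+|a|+\log^+|b|-\log|a-b|$. Taking $D=x-j^*a/\psi(N)$ and $D'=y-j^*b/\psi(N)$ for general $a,b$ gives
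\begin{equation}\label{eq:neron}
\sum_v g_v(x,y)=\frac{h(x)+h(y)}{\psi(N)}-\pr{x,y}\qquad(x\neq y).
\end{equation}

Let $N\geq2$. Put $e_v=108\log p^k$ if $v\mid p$ and $p^k\,\|\,N$, where $k\geq0$. For infinite $v$ put $e_v=A\log N$, with $A$ a large absolute constant. Then $\sum_ve_v\ll\log N$.

\begin{lem}\label{lem:lower}
If $Z$ is an effective divisor on $X_0(N)$ defined over $\Q$, then $g_v(\cdot,Z)\geq-e_v\deg Z/\psi(N)$ everywhere. Consequently, for $x\notin Z$,
\begin{equation}\label{eq:mumford}
\pr{x,Z}\leq\frac1{\psi(N)}\sum_{z\in Z}\bigl(h(x)+h(z)+O(\log N)\bigr).
\end{equation}
\end{lem}

\begin{proof}
The second statement follows from the first and \eqref{eq:neron}. Write $\psi=\psi(N)$. By the minimum principle, it suffices to prove the first statement on the support of $\mu_v$.

Let $v$ be infinite. By symmetry it is enough to bound $g_v(x,y)$ from below when $|j(x)|=|j(y)|=1$. Let $K_t$ be the heat kernel of $Y_0(N)$, whose area is $V=\pi\psi/3$. Let $G=2\pi\int_0^\infty(K_t-1/V)\,dt$ be the hyperbolic Green function (compare \cite{JK}). Then
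\[
g_v(x,y)=G(x,y)-\int G(x,\cdot)\,d\mu_v-\int G(\cdot,y)\,d\mu_v+\iint G\,d\mu_v\,d\mu_v .
\]
Since $G$ pushes forward to the corresponding function of level $1$, the three integrals are $O(1/\psi)$. The values $K_1(x,x)$ and $K_1(y,y)$ are at most their analogues of level $1$, so they are bounded. Selberg's spectral gap $3/16$ \cite{Selberg} and the Cauchy--Schwarz inequality give $|K_t(x,y)-1/V|\ll e^{-3t/16}$ for $t\geq1$. We use this for $t\geq6\log\psi$, and $K_t\geq0$ for smaller $t$. The result is $G(x,y)\geq-O(\log N/\psi)$.

Now let $v\mid p$ and $p^k\,\|\,N$. By Tate's uniformization, $\{|j|>1\}$ is a disjoint union of open discs, one around each cusp $\gamma$. Their boundary points $\xi_\gamma$ make up the support of $\mu_v$. Say that $\gamma$ has type $i$ if its level structure meets $\mu_{p^k}$ in a group of order $p^i$. The special fibre of $X_0(N)$ over $\Z_p$ has $k+1$ irreducible components, one for each type \cite[Theorem 13.4.7]{KM}. So the points $\xi_\gamma$ of type $i$ are conjugate over $\Q_p$, and $g_v(\cdot,Z)$ takes a single value $f_i$ on them.

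Let $r$ be the retraction collapsing each of the discs onto its boundary point. Harmonic functions on discs are constant, so $g_v(\xi_\gamma,y)=g_v(\gamma,r(y))$ for all $y$. For $0\leq a\leq k$ put $u_a=\Delta(p^a\tau)/\Delta(\tau)$ and $Z_a=j^*\infty+\dv u_a$. Both $p^{12a}u_a$ and $1/u_a$ are integral over $\Z[j]$ \cite[Chapter 12]{Lang}. Hence $0\leq\log|u_a|\leq12a\log p$ where $|j|\leq1$, and so $|g_v(Z_a,r(y))|\leq12k\log p$.

At a cusp of type $i$, the multiplicity of $Z_a$ is $p^{i-|a-i|}$ times the width. Counting cyclic subgroups shows that the widths of the cusps of type $i$ add up to $\theta_ip^{-i}\psi$. Here $\theta_i$ is $1$, $\frac p{p+1}$ or $\frac{p-1}{p+1}$, so $\theta_i\geq\frac13$. Therefore
\[
\Bigl|\sum_{i=0}^kp^{-|a-i|}\theta_if_i\Bigr|\leq\frac{12k\log p\cdot\deg Z}{\psi}\qquad(0\leq a\leq k).
\]
The inverse of the matrix $(p^{-|a-i|})$ is tridiagonal, with absolute row sums at most $\frac{p+1}{p-1}\leq3$. Thus $|f_i|\leq e_v\deg Z/\psi$.
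\end{proof}

\section{The height pairing of points of bounded degree}\label{sec:pairing}

The goal of this section is the following formula.

\begin{thm}\label{thm:orth}
Let $d\geq1$ and $\eps>0$, and let $N$ be large in terms of $d$ and $\eps$. Let $x,y$ be non-special points of degree at most $d$ on $X_0(N)$, and let $Z$ be the sum of the conjugates of $y$. Then
\[
\Bigl|\pr{x,Z}-\mathbf 1_Z(x)\frac{h(x)}6\Bigr|\leq\eps\max(h(x),h(y)),
\]
where $\mathbf 1_Z(x)$ is $1$ if $x\in Z$ and $0$ otherwise.
\end{thm}

We work on $X_0(M)$ with $M=4N$. Let $\lambda$ be Legendre's function evaluated at $2\tau$. It is a coordinate on $X_0(4)$, and
\[
j=\frac{16(\lambda^2+14\lambda+1)^3}{\lambda(\lambda-1)^4}.
\]
The map $\lambda\colon X_0(M)\to\mathbb P^1$ has degree $\psi(M)/6$ and is unramified outside $0,1,\infty$. The Weil height of $\lambda(x)$ is $h(x)/6+O(1)$. Put $\rho_v(a)=\min(|a|_v,|a-1|_v)$.

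\subsection{Sheets}

\begin{lem}\label{lem:split}
Put $\kappa_v=1/2$ for infinite $v$ and $\kappa_v=|M|_v^B$ for finite $v$, where $B$ is a large absolute constant. For $a\in\C_v\setminus\{0,1\}$, the cover $\lambda$ is trivial over the disc $|\lambda-a|<\kappa_v\rho_v(a)$.
\end{lem}

\begin{proof}
This is clear for infinite $v$, so let $v\mid p$. If $|j(a)|>1$, then $a$ lies in a disc $|t|<|16|$, where $t$ is $\lambda$, $1-\lambda$ or $1/\lambda$. Let $t_0$ be Tate's coordinate on that disc. The cover is a disjoint union of covers $z^k=t_0$ with $k\mid M$. The disc in the statement is $|t_0/t_0(a)-1|<\kappa_v$, and the binomial series for the $k$-th root converges on it.

If $|j(a)|\leq1$, it suffices to trivialize the $M$-torsion of the Legendre curve. For odd $p$ this curve is an elliptic scheme over $\mathcal O_{\C_v}[[T]]$, with $T=\lambda-a$. For $p=2$, the numbers $|a|$ and $|a-1|$ lie between $|16|$ and $|16|^{-1}$. So the change of variables giving a smooth model at $a$ has bounded size. It then gives an elliptic scheme over $\mathcal O_{\C_v}[[T]]$, where $T$ is $\lambda-a$ divided by a fixed power of $2$.

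By smoothness, an $M$-torsion point at $T=0$ extends to a section $P$. The section $MP$ lies in the formal group, with parameter divisible by $T$. On $|T|<|M|^2$ we can divide it by $M$ in the formal group, using the logarithm and exponential if $p\mid M$. Subtracting the result from $P$ gives the required torsion section.
\end{proof}

For a non-cuspidal point $x$ with $\lambda(x)=a$, let $U_v(x)$ be the sheet through $x$ over this disc. For $y\neq x$ put
\[
m_v(x,y)=\log\frac{\kappa_v\rho_v(a)}{|\lambda(y)-a|_v}\ \text{ if }y\in U_v(x),\qquad m_v(x,y)=0\ \text{ otherwise},
\]
and let $m(x,y)=\sum_vm_v(x,y)\geq0$.

\begin{lem}\label{lem:compare}
Let $Z$ be a reduced effective divisor on $Y_0(M)$, defined over $\Q$ and of degree at most $d$. Let $x\in Y_0(M)(\Qbar)$, and let $H$ bound the heights of $x$ and of the points of $Z$. Then
\[
\pr{x,Z}=\mathbf 1_Z(x)\frac{h(x)}6-\sum_{y\in Z,\ y\neq x}m(x,y)+O_d\Bigl(\log M+\frac{\nu(M)}{\psi(M)}H\Bigr).
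\]
\end{lem}

\begin{proof}
We extend $g_v$, and every other Green function below, to the diagonal by
\[
g_v(x,x)=\lim_{x'\to x}\bigl(g_v(x',x)+\log|\lambda(x')-\lambda(x)|\bigr).
\]
Then \eqref{eq:neron} also holds for $x=y$. On $X_0(4)$ this is because $g_v^4(a,b)+\log|a-b|$ has the form $\varphi_v(a)+\varphi_v(b)$. On $X_0(M)$, sum over the fibre of $\lambda$ through $x$, which has class zero, and subtract the off-diagonal terms.

Let $a=\lambda(x)$ and put $m_v(x,x)=\log\rho_v(a)$, so that $\sum_vm_v(x,x)=-h(x)/6+O(1)$. Let $\mathcal C$ be the sum of the cusps. By \eqref{eq:neron} and Lemma \ref{lem:lower}, $\sum_v|g_v(x,\mathcal C)|\leq H\nu(M)/\psi(M)+O(\log M)$. So it is enough to show that
\begin{equation}\label{eq:local}
g_v(x,Z)=\sum_{y\in Z}m_v(x,y)+O_d\bigl(e_v+|g_v(x,\mathcal C)|\bigr)
\end{equation}
for every $v$, where $e_v$ refers to the level $M$.

Say that $a$ is \emph{near a cusp} if $v$ is finite and $|j(a)|>1$, or if $v$ is infinite and $|t(a)|<1/4$ for one of $t=\lambda,1-\lambda,1/\lambda$. In these two cases let $W_0\ni a$ be the disc $|t|<|16|$ from the previous proof or the disc $|t|<1$, respectively. Otherwise let $W_0=\lambda(U_v(x))$. Let $W$ be the component of $\lambda^{-1}(W_0)$ through $x$. It is a unit disc, and $W\to W_0$ is $z\mapsto z^k$ in suitable coordinates, with $k\mid M$. Let $G_W$ and $G_{W_0}$ be the Green functions of these discs, extended by zero.

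The measure $\mu_v$ vanishes on $W$ if $v$ is finite. If $v$ is infinite it has a potential of size $O(1/\psi(M))$ on $W$, because it comes from $X_0(4)$. Lemma \ref{lem:lower} and the minimum principle on $W$ therefore give
\begin{equation}\label{eq:disc}
g_v(\cdot,Z')\geq G_W(\cdot,Z')-O\bigl(e_v\deg Z'/\psi(M)\bigr)\quad\text{on }W
\end{equation}
for every effective $Z'$ defined over $\Q$.

Let $\overline Z=\lambda^{-1}(\lambda(Z))$, which has degree at most $d\psi(M)/6$. Up to $O(e_v)$, the function $g_v^4$ is minus the logarithm of the chordal distance. So $g_v^4(\cdot,b)=G_{W_0}(\cdot,b)+O(e_v)$ near $a$, for every $b$. Pulling back, we get $g_v(\cdot,\overline Z)=G_W(\cdot,\overline Z)+O_d(e_v)$ near $x$. Now apply \eqref{eq:disc} to both $Z$ and $\overline Z-Z$, and pass to the limit at $x$. This gives
\[
g_v(x,Z)=G_W(x,Z)+O_d(e_v).
\]

If $a$ is not near a cusp, then $G_W(x,y)=m_v(x,y)+O(e_v)$ by definition, and \eqref{eq:local} follows. Suppose that $a$ is near a cusp. For $y\in U_v(x)$, the numbers $|z(y)/z(x)-1|$ and $|\lambda(y)-a|/\rho_v(a)$ agree up to a factor $\exp O(e_v)$. For the other $y\in W$, the first number is at least $\exp(-O(e_v))$. Hence, for all $y$,
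\[
|G_W(x,y)-m_v(x,y)|\leq-\log|z(x)|+O(e_v).
\]
Finally $-\log|z(x)|=G_W(x,\mathcal C)\leq g_v(x,\mathcal C)+O(e_v)$ by \eqref{eq:disc}. This proves \eqref{eq:local}.
\end{proof}

\subsection{An auxiliary polynomial}

As a function of $\lambda$, the variable $\tau$ is a ratio of two solutions of
\[
\phi''+\frac14\Bigl(\frac1{\lambda^2}-\frac1{\lambda(\lambda-1)}+\frac1{(\lambda-1)^2}\Bigr)\phi=0 .
\]
Let $s_a$ be the ratio of solutions with $s_a(\lambda)=(\lambda-a)+O((\lambda-a)^3)$. If $a=\lambda(\tau_1)$ and $b=\lambda(\tau_2)$ with $\tau_2$ close to $\tau_1$, and dots denote derivatives in $\tau$, then
\begin{equation}\label{eq:s}
\frac1{s_a(b)}=\frac1{\dot\lambda(\tau_1)(\tau_2-\tau_1)}-\frac{\ddot\lambda(\tau_1)}{2\dot\lambda(\tau_1)^2}.
\end{equation}
Put $u_1=(b-a)/a$ and $u_2=(b-a)/(a-1)$. In the variable $t=(\lambda-a)/(b-a)$, the coefficient of the differential equation becomes $\frac14(U_1^2-U_1U_2+U_2^2)$, with $U_i=u_i/(1+u_it)$. Evaluate its two normalized solutions at $t=1$. We obtain power series in $u_1,u_2$ with constant term $1$, whose terms of degree $n$ have denominators dividing $2^n(n+1)!$. Therefore
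\[
\frac{b-a}{s_a(b)}=F(u_1,u_2)
\]
for a fixed series $F\in\Q[[u_1,u_2]]$ with $F(0,0)=1$. For $v\mid p$, its coefficients of degree $n$ are at most $r_v^{-n}$ in absolute value, where $r_v=|2|_v|p|_v^{1/(p-1)}$. For infinite $v$, fix $0<r_v<1$ such that $F$ converges absolutely for $|u_i|\leq r_v$.

On $\mathbb A^7$, with coordinates $u=(u_1,\dots,u_4)$ and $c=(c_0,c_1,c_2)$, consider
\[
R(u,c)=c_0+c_1F(u_1,u_2)+c_2F(u_3,u_4).
\]
Let $\mathcal U$ be the open set where $u_i\neq0,-1$ for all $i$, $u_1\neq u_2$, $u_3\neq u_4$ and $c_1\neq0$. On $\mathcal U$ we recover the functions $a=u_2/(u_2-u_1)$ and $b=a(1+u_1)$. We define $\tilde a,\tilde b$ from $u_3,u_4$ in the same way. Norms of vectors are maximum norms.

\begin{lem}\label{lem:aux}
Let $V\subseteq\mathbb A^7$ be an irreducible closed subvariety over $\Qbar$ which meets $\mathcal U$ and is stable under scaling $c$. Suppose that $a$ is not constant on $V$, and that $j(a)$ and $j(\tilde a)$ satisfy no modular equation on $V$. Let $K\geq1$ be an integer.

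Then there are $n\geq1$, a polynomial $P\notin I(V)$ of degree at most $n$, homogeneous of some degree $n_0$ in $c$, and constants $C_v$, almost all equal to $1$, with the following property. If $(u,c)\in V(\C_v)$ satisfies $|u|\leq e^{-s}r_v$ with $s>0$, and $R(u,c)=0$, then $|P(u,c)|\leq C_v|c|^{n_0}e^{-Kns}$.
\end{lem}

\begin{proof}
We first show that $R$ does not vanish on a non-empty open subset of $V(\C)$ close to the origin. Suppose that it does. Choose an algebraic curve in $V\cap\mathcal U$ through a very general point of that subset, in a general direction. Then $a$ is not constant on the curve, and $j(a)$, $j(\tilde a)$ satisfy no modular equation on it. Let $L$ be its function field, and lift $a,b,\tilde a,\tilde b$ locally to $\tau_1,\dots,\tau_4$. By \eqref{eq:s}, the equation $R=0$ gives
\begin{equation}\label{eq:dep}
\ddot\lambda(\tau_1)\in L\bigl(\tau_1,\dots,\tau_4,\dot\lambda(\tau_1),\dot\lambda(\tau_3),\ddot\lambda(\tau_3)\bigr).
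\end{equation}

Choose representatives $\tau_i$, $i\in I$, for the $\mathrm{GL}_2^+(\Q)$-orbits of the non-constant $\tau_i$. We may include $\tau_1$, and also $\tau_3$ if it is not constant. The Ax--Schanuel theorem of Pila and Tsimerman \cite{PT} says that these $\tau_i$, together with the values at them of $j$ and its first two derivatives, generate a field of transcendence degree at least $3|I|+1$ over $\C$. All the $j(\tau_i)$ lie in $L$. So the $3|I|$ functions $\tau_i,\dot\lambda(\tau_i),\ddot\lambda(\tau_i)$ are algebraically independent over $L$, which contradicts \eqref{eq:dep}.

Let $e=\dim V$, and let $\mathfrak m$ be the ideal of the origin. We have shown that $R$ vanishes on no analytic branch of $V$ at the origin. By the theory of the Hilbert--Samuel function,
\[
\dim\Qbar[[u,c]]/\bigl(I(V),R,\mathfrak m^k\bigr)\ll_Vk^{e-1}.
\]
The polynomials of degree at most $n$ span a space of dimension $\gg n^e$ modulo $I(V)$. So for large $n$ there is $P\notin I(V)$ of degree at most $n$ with
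\[
P=P_1+P_2R+S,
\]
where $P_1\in I(V)$ and $P_2$ are polynomials and $S\in\mathfrak m^{(K+1)n}$. Since $I(V)$ and $R$ are homogeneous in $c$, we may assume that every term is homogeneous of the same degree $n_0\leq n$ in $c$. Then every monomial of $S$ has degree at least $Kn$ in $u$. At the points in the statement we have $P=S$. The bound now follows from $S=P-P_1-P_2R$ and the estimates for the coefficients of $F$.
\end{proof}

\subsection{Bounding the proximity of two points}

\begin{proposition}\label{prop:gcd}
Let $M$ be large in terms of $d$ and $\eps$. Let $x\neq y$ be non-special points of degree at most $d$ on $X_0(M)$, and put $H=\max(h(x),h(y))$. Then $m(x,y)\leq\eps H$.
\end{proposition}

\begin{proof}
Implied constants may depend on $d$. Put $\tilde\lambda=\lambda\circ w_M$, and let $a,b,\tilde a,\tilde b$ be the numbers $\lambda(x),\lambda(y),\tilde\lambda(x),\tilde\lambda(y)$. They have height $O(H)$. We may assume $a\neq b$, since otherwise $m(x,y)=0$. Near $x$ write
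\[
\tilde\lambda-\tilde a=\alpha(\lambda-a)\bigl(1+\beta(\lambda-a)+\cdots\bigr),\qquad\alpha,\beta\in\Qbar,\ \alpha\neq0 .
\]
Define $u$ from $a,b,\tilde a,\tilde b$ as above, and put
\[
c=\bigl(\beta(b-a)(\tilde b-\tilde a),\ \tilde a-\tilde b,\ \alpha(b-a)\bigr).
\]

\emph{Step 1: the height of $(u,c)$.} Put $\eta_v=0$ for finite $v$, and $\eta_v=\log(A_dH)$ with $A_d$ large for infinite $v$. We claim that on $U_v(x)$, for $s>\eta_v$,
\begin{equation}\label{eq:schwarz}
|\lambda-a|\leq e^{-s}\kappa_v\rho_v(a)\quad\Longrightarrow\quad|\tilde\lambda-\tilde a|\leq e^{\eta_v-s}\rho_v(\tilde a).
\end{equation}
For finite $v$ this holds because $\tilde\lambda/\tilde a$ and $(\tilde\lambda-1)/(\tilde a-1)$ are units on a disc, with value $1$ at its centre. For infinite $v$ it follows from the Schwarz--Pick lemma. Indeed, the hyperbolic metric of $\C\setminus\{0,1\}$ has density $\gg\rho_v^{-1}(1+|\log\rho_v|)^{-1}$, and $|\log\rho_v(\tilde a)|\ll H$. By \eqref{eq:schwarz} and Cauchy's estimates, $\alpha$ and $\alpha\beta$ have height $O(H)$. Hence so do $u$ and $c$.

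\emph{Step 2: a relation at the places where $y$ is close to $x$.} Both $s_a(\lambda)$ and $s_{\tilde a}(\tilde\lambda)$ are M\"obius functions of $\tau$ vanishing at $x$. Comparing their expansions gives the identity of Laurent series
\begin{equation}\label{eq:mobius}
\frac\alpha{s_{\tilde a}(\tilde\lambda)}-\frac1{s_a(\lambda)}+\beta=0 .
\end{equation}
Put $t_v=m_v(x,y)-\eta_v+\log r_v$, and let $\Sigma$ be the set of places with $t_v>0$. For $v\in\Sigma$, \eqref{eq:schwarz} gives $|u|_v\leq e^{-t_v}r_v$. It also shows that, once we multiply \eqref{eq:mobius} by $(\lambda-a)(\tilde\lambda-\tilde a)$, all terms converge on the disc $|\lambda-a|\leq|b-a|$ in $U_v(x)$. Evaluating at $y$, we get $R(u,c)=0$ in $\C_v$.

A finite place with $m_v(x,y)>0$ has $|u_1|_v<1$. So such places lie over $O(H)$ rational primes. The sum of $\log p/(p-1)$ over these primes is $O(\log H)$. Hence
\[
m(x,y)\leq\sum_{v\in\Sigma}t_v+O(\log H).
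\]
By \eqref{eq:MW}, it remains to show that $\sum_{v\in\Sigma}t_v\leq\eps H/2$. We may assume that $\Sigma$ is not empty. Then $\tilde a\neq\tilde b$, since otherwise $R(u,c)=c_2\neq0$. Thus $(u,c)\in\mathcal U$.

\emph{Step 3: induction.} Let $V\subseteq\mathbb A^7$ be irreducible, closed and stable under scaling $c$. We show by induction on $\dim V$ that the required inequality holds whenever $(u,c)\in V$ and $M$ is large in terms of $V$, $d$ and $\eps$. The case $V=\mathbb A^7$ is the proposition.

We may assume that $V$ meets $\mathcal U$. If $a$ is constant on $V$, then $M$ is bounded by \eqref{eq:MW}. If $j(a)$ and $j(\tilde a)$ satisfy the modular equation of some level on $V$, then that level is $M$, because $x$ is not a CM point. In the remaining case we apply Lemma \ref{lem:aux}. At every place $|P(u,c)|\leq C_v|c|^{n_0}\max(1,|u|)^n$, after enlarging finitely many $C_v$. If $P(u,c)\neq0$, the product formula gives
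\[
Kn\sum_{v\in\Sigma}t_v\leq n\cdot O_d(H)+O_{V,K}(1).
\]
This suffices if $K$ was chosen large in terms of $d$ and $\eps$. If $P(u,c)=0$, then $(u,c)$ lies on one of the finitely many components of $V\cap\{P=0\}$. These are stable under scaling $c$ and have smaller dimension.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:orth}]
The map $\pi\colon X_0(4N)\to X_0(N)$ has degree at most $6$ and is unramified at non-special points. If $\pi(x')=x$, then $\pr{x,Z}=\pr{x',\pi^*Z}$. Apply Lemma \ref{lem:compare} and Proposition \ref{prop:gcd} with $6d$ in place of $d$, and use \eqref{eq:MW}.
\end{proof}

\section{Hecke correspondences and central $L$-values}\label{sec:hecke}

Let $\T_n$ be the correspondence on $X_0(N)$ sending $(E,C)$ to $\sum(E/B,C')$. Here $B$ runs over the subgroups of order $n$, and $C'$ over the cyclic subgroups of order $N$ of $E/B$ containing the image of $C$. It is defined over $\Q$, and it is given by the matrices of determinant $n$ in the order $\mathcal O=\left(\begin{smallmatrix}\Z&\Z\\N\Z&\Z\end{smallmatrix}\right)$. As $\mathcal O$ is stable under adjugation, $\T_n$ is symmetric. So its operator norm for the height pairing is at most $\deg\T_n$. For non-special $x$, the multiplicity of $y$ in $\T_nx$ is $1$ if $n=k^2\delta(x,y)$ for an integer $k$, and $0$ otherwise.

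Sorting the terms by $e=|B\cap C|$ gives $\deg\T_n\leq\sum_{e\mid(n,N)}\psi(e)\sigma_1(n/e)\leq n^3$. It follows that, for $X>0$,
\begin{equation}\label{eq:deg}
\sum_{n\leq X}\frac{\deg\T_n}n\leq\zeta(2)X\sum_{e\mid N}\frac{\psi(e)}{e^2}\ll X\frac{\psi(N)}N .
\end{equation}

\begin{lem}\label{lem:afe}
For $D\in J_0(N)(\Q)\otimes\R$ and $t>0$,
\[
\sum_{n\geq1}\frac{e^{-2\pi n/t}}n\,\T_nD=w_N\sum_{n\geq1}\frac{e^{-2\pi nt/N}}n\,\T_nD .
\]
\end{lem}

\begin{proof}
Consider the operators $\mathcal L(s)=\sum\T_nn^{-s}$ and $\Lambda(s)=N^{s/2}(2\pi)^{-s}\Gamma(s)\mathcal L(s)$ on $S_2(\Gamma_0(N))$. Up to the factor $N^{s/2}$, the matrix coefficients of $\Lambda$ are the zeta integrals of Godement and Jacquet for the characteristic function of $\widehat{\mathcal O}=\mathcal O\otimes\widehat\Z$. The Fourier transform of this function is $1/N$ times the characteristic function of $\left(\begin{smallmatrix}0&-1\\N&0\end{smallmatrix}\right)^{-1}\widehat{\mathcal O}$. So \cite[Theorems 3.3 and 13.8]{GJ} give the following two facts.
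\begin{enumerate}
\item $\Lambda$ is entire and bounded in vertical strips, and $\Lambda(s)=-w_N\Lambda(2-s)$. The sign is the archimedean one, familiar from newforms, on which $\T_n=T_n$.
\item On the span of the forms coming from a newform $f$ of level dividing $N$, the quotient $\mathcal L(s)/L(f,s)$ is entire.
\end{enumerate}
By (1) and Mellin inversion,
\[
\mathcal L(1)=\sum_{n\geq1}\bigl(e^{-2\pi n/t}-w_Ne^{-2\pi nt/N}\bigr)\frac{\T_n}n .
\]
This is an element of $\operatorname{End}_\Q(J_0(N))\otimes\R$, an algebra which acts faithfully on cusp forms. By (2), it kills the isotypic factors with $L(f,1)=0$. The other factors have finitely many rational points, by Kolyvagin--Logachev and Kato \cite[Corollary 14.3]{Kato}. Hence $\mathcal L(1)D=0$.
\end{proof}

\begin{proposition}\label{prop:key}
Let $N$ be large in terms of $d$ and $\eps$. Let $x$ be a non-special point of degree at most $d$ on $X_0(N)$, with Galois orbit $D$. Then
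\[
\sum_{x'\in D}\frac1{\delta(x',x)}\leq\sum_{x'\in D}\frac1{\delta(x',w_Nx)}+\eps .
\]
\end{proposition}

\begin{proof}
Call the two sums $S$ and $S'$, and put $h=h(x)$. Let $k_n$ and $k_n'$ be the multiplicities of $x$ and $w_Nx$ in $\T_nD$. Then $\sum k_n/n=\zeta(2)S$ and $\sum k'_n/n=\zeta(2)S'$. Fix $t\geq1$, let $N\to\infty$, and pair the identity of Lemma \ref{lem:afe} with $x$.

On the left, for fixed $n$, the points of $\T_nD$ have bounded degree and height $h+O_n(1)$. So Theorem \ref{thm:orth} gives $\pr{x,\T_nD}=(k_n/6+o(1))h$. Moreover $|\pr{x,\T_nD}|=|\pr{D,\T_nD}|/\deg D\leq n^3\pr{x,D}$ for all $n$, which controls the tail of the series. We also have
\[
\sum_n\frac{k_n}n\bigl(1-e^{-2\pi n/t}\bigr)\leq d\sum_{k\geq1}\min\Bigl(\frac1{k^2},\frac{2\pi}t\Bigr)\ll\frac d{\sqrt t}.
\]
So the left side is $\frac h6\bigl(\zeta(2)S+O(d/\sqrt t)+o(1)\bigr)$.

On the right, the divisor $\T_nD-k_n'w_ND$ is effective, is defined over $\Q$, and does not contain $w_Nx$. By \eqref{eq:mumford},
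\[
\pr{w_Nx,\T_nD}\leq k_n'\pr{x,D}+\frac{d\deg\T_n}{\psi(N)}\bigl(2h+O(\log nN)\bigr).
\]
The weights $e^{-2\pi nt/N}/n$ are positive. By \eqref{eq:deg}, partial summation and \eqref{eq:MW}, the right side is therefore at most $\frac h6\bigl(\zeta(2)S'+O(d/t)+o(1)\bigr)$. Taking $t$ large proves the claim.
\end{proof}

\section{Results for large $N$}\label{sec:large}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $x=(E,C)$ be a non-special point over a quadratic field with automorphism $\sigma$. Apply Proposition \ref{prop:key} with $\eps=1/4$. Its left side is at least $1$, and $\delta(x,w_Nx)=N$. So for large $N$ the point $x$ is not rational, and $\delta(x^\sigma,w_Nx)<2$. This means that $x^\sigma=w_Nx$. In particular $\delta(E,E^\sigma)=N$.

If $N$ is composite, it has a proper divisor $N_1\geq\sqrt N$. The same argument applied to $(E,C[N_1])$ gives $\delta(E,E^\sigma)=N_1$, a contradiction.
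\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:degree}]
Let $x=(E,C)$. Following Elkies \cite{Elkies}, we view the isogeny class of $E$ as the restricted product of its $\ell$-isogeny trees. Its stabilizer $G\subseteq\Gal(\Qbar/\Q)$ acts on each tree. Let $o_\ell$ be the centre of the $G$-orbit of $E$ in the $\ell$-tree. It is a vertex or the midpoint of an edge, and $G$ fixes it.

Of the two vertices given by $E$ and $E/C$, let $z_\ell$ be one which is farthest from $o_\ell$, and let $r_\ell$ be its distance from $o_\ell$. Put
\[
s=\prod_{r_\ell\notin\Z}\ell,\qquad m=\prod_\ell\ell^{\lfloor r_\ell\rfloor},\qquad N'=sm^2=\prod_\ell\ell^{2r_\ell}.
\]
Then $N\mid N'$. Let $\Omega_\ell$ be the sphere of radius $r_\ell$ about $o_\ell$. It has $\nu(\ell^{2r_\ell})$ vertices, so $\Omega=\prod\Omega_\ell$ has $\nu(N')$ elements. The stabilizer of $x$ fixes $z=(z_\ell)$, so the size of the orbit $O=Gz\subseteq\Omega$ divides $\deg x$. It suffices to show that $s>1$ and $O=\Omega$. We use Proposition \ref{prop:key} with $\eps=1/(5d^2)$.

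Call a curve a \emph{corner} if it lies within distance $1/2$ of $o_\ell$ for every $\ell$. For $y\in\Omega$, let $y^\circ$ be the corner farthest from $y$. The cyclic isogeny $y^\circ\to y$ is a point of $X_0(sm)$, and $sm\geq\sqrt N$. For $y=z$ this point has degree at most $d$, and its conjugates in the isogeny class are indexed by $O$. By \eqref{eq:delta}, Proposition \ref{prop:key} gives
\begin{equation}\label{eq:form}
\sum_{y,y'\in O}\bigl(A(y,y')-B(y,y')\bigr)\leq\eps|O|,
\end{equation}
where $A=\bigotimes A_\ell$ and $B=\bigotimes B_\ell$ are the following matrices. We have $A_\ell(y,y')=\ell^{-\operatorname{dist}(y,y')}$. If $\ell\nmid s$, all entries of $B_\ell$ are $\ell^{-r_\ell}$. If $\ell\mid s$, then $B_\ell(y,y')$ is $\ell^{-r_\ell-1/2}$ when $y,y'$ lie on the same side of $o_\ell$, and $\ell^{-r_\ell+1/2}$ otherwise.

The diagonal entries of $A$ are $1$, and all entries of $B$ are at most $1/m$. So \eqref{eq:form} gives $m\leq2d$. Hence $s\geq N/(4d^2)$ is large.

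Next we show that $G$ is transitive on the corners. The divisors of $s$ form a group under multiplication modulo squares, written $*$, which acts simply transitively on the corners. The group $G$ acts through a subgroup $W$ with $|W|\leq d$. Let $t\mid s$ with $t\geq\sqrt s$. Proposition \ref{prop:key}, applied to a $t$-isogeny between two corners, gives
\[
\sum_{u\in W}\Bigl(\frac1u-\frac1{u*t}\Bigr)\leq\eps .
\]
Let $\chi$ be a random character of the group of divisors, where the signs $\chi(\ell)$ are independent and have mean $1/\ell$. Then $\chi(u)$ has mean $1/u$. So the sum equals $2|W|$ times the probability that $\chi$ is trivial on $W$ and $\chi(t)=-1$. If $t\notin W$, these are $\log_2|W|+1$ independent linear conditions. Each sign takes each value with probability at least $1/4$. The sum is then at least $1/(2|W|)>\eps$, which is impossible. So $W$ contains all divisors $t\geq\sqrt s$, and these generate the group. In particular $2^{\omega(s)}\leq d$, where $\omega(s)$ is the number of prime factors of $s$.

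Finally we examine the quadratic form in \eqref{eq:form}. Let $\mathcal V_\ell$ be the space of functions on $\Omega_\ell$ spanned by the constants and, if $\ell\mid s$, by the function equal to $\pm1$ on the two sides. These functions are eigenvectors of both $A_\ell$ and $B_\ell$, and $B_\ell$ vanishes on $\mathcal V_\ell^\perp$. On the constants both eigenvalues are $1+1/\ell$ (or $1$ if $r_\ell=0$). On the sign function, $B_\ell$ has eigenvalue $1/\ell-1$.

The distance on $\Omega_\ell$ is ultrametric, so $A_\ell$ is a positive combination of matrices of equivalence relations. The identity occurs with coefficient at least $1-1/\ell$ if $\ell\mid s$, and at least $1-1/\ell^2$ otherwise. These numbers are therefore lower bounds for the eigenvalues of $A_\ell$. It follows that $A-B$ is positive semidefinite on $\mathcal V=\bigotimes\mathcal V_\ell$. On $\mathcal V^\perp$ it equals $A$, whose eigenvalues are at least $2^{-\omega(s)}/\zeta(2)\geq1/(2d)$.

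By \eqref{eq:form}, the projection of the indicator function of $O$ to $\mathcal V^\perp$ has squared norm at most $2d^2\eps<1/2$. Now $\mathcal V$ consists of the functions that are constant on the fibres of $y\mapsto y^\circ$. A fibre meeting both $O$ and its complement would contribute at least $1/2$ to this squared norm. Since $O$ meets every fibre, $O=\Omega$.
\end{proof}

\section{Results for multiples of the bielliptic levels}\label{sec:exact}

In this section $p$ is one of the primes in Table \ref{table}. The curve $X_0^+(p)$, with its cusp as origin, is an elliptic curve of rank $1$. The table gives its minimal model and the $\sx$-coordinates of all its integral points \cite{LMFDB}; each coordinate belongs to two points. It also lists the discriminants of the imaginary quadratic orders of class number one in which $p$ splits.

\begin{table}[h]
\begin{tabular}{|c|c|c|c|}
\hline
$p$ & $[a_1,a_2,a_3,a_4,a_6]$ & $\sx$ & CM\\
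\hline
53 & $[1,-1,1,0,0]$ & $0,1,2,10$ & $-4,-7,-11,-16,-28,-43,-163$\\
61 & $[1,0,0,-2,1]$ & $-1,0,1,7$ & $-3,-4,-12,-16,-19,-27,-163$\\
79 & $[1,1,1,-2,0]$ & $-2,0,1,33$ & $-3,-7,-12,-27,-28,-43$\\
83 & $[1,1,1,1,0]$ & $0,1,4$ & $-8,-19,-43,-67,-163$\\
89 & $[1,1,1,-1,0]$ & $-1,0,2$ & $-4,-8,-11,-16,-67$\\
101 & $[0,1,1,-1,-1]$ & $-1,1,13$ & $-4,-16,-19,-43$\\
131 & $[0,-1,1,1,0]$ & $0,2$ & $-8,-19,-67,-163$\\
\hline
\end{tabular}
\medskip
\caption{Integral points and CM points on $X_0^+(p)$}\label{table}
\end{table}

The Manin constant of these curves is $1$, so $\sx=q^{-2}+\cdots\in\Z((q))$. Being invariant under $w_p$, the function $\sx$ is therefore integral over $\Z[j]$. So a rational point of $X_0^+(p)$ with integral $j$-invariant is an integral point.

\begin{lem}\label{lem:fields}
Two distinct non-CM integral points of $X_0^+(p)$ never lift to $X_0(p)$ over the same quadratic field.
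\end{lem}

\begin{proof}
Each discriminant in the table gives a different integral CM point, which lifts over an imaginary quadratic field. This leaves at most one further integral point, unless $p=79$ or $101$, where it leaves two.

For these two primes we use the models in \cite[Section 9]{NV}, on which $w_p$ changes the sign of the last coordinate. For $p=79$ put $\sx=(x_2-x_3-x_4)/x_4$ and $s=x_3/x_4$. For $p=101$ put $\sx=(x_4-2x_5+x_6)/x_6$ and $s=x_5/x_6$. Elimination gives, respectively,
\[
(1-\sx)s^2+(3\sx-1)s+\sx^2=0,\qquad(\sx+1)s^2-(4\sx+3)s-(\sx^2-4\sx-3)=0 .
\]
The discriminants in $s$ are the $2$-division polynomials of the minimal models, so $\sx$ is the coordinate used in the table.

The points of $X_0(79)$ with $\sx=33$ are
\[
(2240:-361:59:-9:2:\pm\sqrt{6495813}),\quad(17920:3481:665:121:16:\pm\sqrt{182849933}).
\]
Both fields are real, and $7$ splits in the first and ramifies in the second. The points of $X_0(101)$ with $\sx=13$ are
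\begin{gather*}
(2328:-668:195:-52:18:-3:2:\pm4\sqrt{260201}),\\
(24347:7168:2089:594:160:38:7:\pm\sqrt{345098837}).
\end{gather*}
Both fields are real, and $2$ splits in the first and is inert in the second.
\end{proof}

\begin{lem}\label{lem:integral}
Let $\ell\neq p$ be a prime, and let $x$ be a non-cuspidal quadratic point on $X_0(p\ell)$ with $x^\sigma=w_px$. Then $j(x)$ is an algebraic integer.
\end{lem}

\begin{proof}
Let $\mathcal F$ consist of the $w_p$-invariant newforms $f$ of level $p\ell$ with $L(f,1)\neq0$, together with the forms $g(\tau)+pg(p\tau)$ for the newforms $g$ of level $\ell$ with $L(g,1)\neq0$. We claim the following. If $r\nmid p\ell$ is a prime and $\Phi\in\Z[X]$ vanishes at $a_r(f)$ for all $f\in\mathcal F$, then
\begin{equation}\label{eq:eis}
(p+1)(\ell-1)\mid24\,\Phi(r+1).
\end{equation}

Newforms of level $p$ fixed by $w_p$ have vanishing central value. So every cusp form has integral zero over the chain $\Phi(T_r)(1+w_p)\{0,\infty\}$. By Abel's theorem its boundary $\Phi(r+1)(1+w_p)((\infty)-(0))$ is principal. Up to a constant, the function with this divisor must be
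\[
\Bigl(\frac{\eta(\ell\tau)\eta(p\ell\tau)}{\eta(\tau)\eta(p\tau)}\Bigr)^k=q^{\Phi(r+1)}(1+kq+\cdots),\qquad k=\frac{24\,\Phi(r+1)}{(p+1)(\ell-1)} .
\]
Its coefficients have bounded denominators, and some power of it has integer coefficients. By Gauss's lemma $k\in\Z$, which proves \eqref{eq:eis}. Taking $\Phi=1$ shows that $\mathcal F$ is not empty.

Suppose that $|j(x)|_v>1$ at a place above a prime $r_0$. After applying an Atkin--Lehner involution, $x$ is the Tate curve with parameter $q$ and subgroup $\mu_{p\ell}$. Then $x^\sigma$ has parameter $q^p$. So $r_0$ splits in $\Q(x)$, and $q\in r_0\Z_{r_0}$.

The class $(1+w_p)(x-\infty)$ is rational. By \cite[Corollary 14.3]{Kato}, the abelian logarithm attached to each $f=\sum a_nq^n\in\mathcal F$ vanishes on it. Thus
\begin{equation}\label{eq:log}
\sum_{n\geq1}\frac{a_n}nq^n=0
\end{equation}
for every embedding of the coefficients into $\Qbar_{r_0}$. The first term dominates unless $r_0=2$ and $v_2(q)=1$, so we assume that this is the case. We use the fact that a totally real algebraic integer with all conjugates in $(-\sqrt2,\sqrt2)$ is $0$ or $\pm1$.

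\smallskip
\noindent$\boxed{\ell\neq2}$ By \eqref{eq:log}, $(a_2-1)/2$ is an algebraic integer, and hence so is $(a_2^2-5)/4$. Since $|a_2|\leq2\sqrt2$, we get $a_2^2\in\{1,5\}$. Now \eqref{eq:eis} with $r=2$ and $\Phi=(X^2-1)(X^2-5)$ gives $p+1\mid768$, which is false.

\smallskip
\noindent$\boxed{\ell=2}$ Every $f\in\mathcal F$ is new and has root number $+1$, so $a_2=1$. With $\Theta(X)=\sum_{k\geq0}X^{2^k}/2^k$, equation \eqref{eq:log} reads $\sum_{n\text{ odd}}a_n\Theta(q^n)/n=0$. For $n\geq3$ the valuation of $\Theta(q^n)$ is $n$. So $a_3\equiv c\pmod4$ for some $c\in\{0,\pm1,2\}$ depending only on $q$. Since $|a_3|\leq2\sqrt3$, the number $(a_3-c)/4$ is $0$ or $\pm1$. Hence all the values of $a_3$ lie in one of the sets $\{0\}$, $\{1,-3\}$, $\{-1,3\}$, $\{2,-2\}$.

By \eqref{eq:eis} with $r=3$, the number $p+1$ divides $96$, $504$, $120$ or $288$. This leaves only $p=83$. The group $X_0^+(83)(\Q)$ is generated by $Q=(0,0)$, which has order $4$ modulo $2$, and $\sx(4Q)=-3/16$. So a rational point reducing to the cusp modulo $2$ has $v_2(q)\geq2$, a contradiction.
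\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
If $n$ is composite, all points of degree at most $2$ on $X_0(n)$ are special by \cite{NV}, and there is nothing more to prove. So let $n=p$ be a prime in Table \ref{table}. We may assume that $N=p\ell$ with $\ell$ prime. Suppose that $x=(E,C)\in X_0(N)(K)$ is non-special, where $K$ is quadratic with automorphism $\sigma$. By \cite{Mazur,Box,NV}, every non-cuspidal point $(E_1,C_1)\in X_0(p)(K)$ satisfies $E_1^\sigma=E_1/C_1$.

If $\ell=p$, apply this to the two $p$-isogenies from $E/C[p]$ to $E$ and to $E/C$. We get $E=E/C$, which is impossible without CM.

If $\ell\neq p$, apply it to $(E,C[p])$ and $(E/C[\ell],C/C[\ell])$. We get $E^\sigma=E/C[p]$ and $(E/C)^\sigma=E/C[\ell]$, that is, $x^\sigma=w_px$. By Lemma \ref{lem:integral}, $E$ has integral $j$-invariant, and so does the isogenous curve $E/C[\ell]$. Our two points of $X_0(p)(K)$ therefore lie over distinct non-CM integral points of $X_0^+(p)$. This contradicts Lemma \ref{lem:fields}.
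\end{proof}

\begin{thebibliography}{99}

\bibitem{AKMNOV} N. Ad\v zaga, T. Keller, P. Michaud-Jacobs, F. Najman, E. Ozman and B. Vukorepa, \emph{Computing quadratic points on modular curves $X_0(N)$}, Math. Comp. 93 (2024).

\bibitem{BP} Yu. Bilu and P. Parent, \emph{Serre's uniformity problem in the split Cartan case}, Ann. of Math. 173 (2011).

\bibitem{BPR} Yu. Bilu, P. Parent and M. Rebolledo, \emph{Rational points on $X_0^+(p^r)$}, Ann. Inst. Fourier 63 (2013).

\bibitem{Bombieri} E. Bombieri, \emph{On $G$-functions}, in Recent progress in analytic number theory, vol. 2, Academic Press, 1981.

\bibitem{Box} J. Box, \emph{Quadratic points on modular curves with infinite Mordell--Weil group}, Math. Comp. 90 (2021).

\bibitem{BN} P. Bruin and F. Najman, \emph{Hyperelliptic modular curves $X_0(n)$ and isogenies of elliptic curves over quadratic fields}, LMS J. Comput. Math. 18 (2015).

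\bibitem{BCZ} Y. Bugeaud, P. Corvaja and U. Zannier, \emph{An upper bound for the G.C.D. of $a^n-1$ and $b^n-1$}, Math. Z. 243 (2003).

\bibitem{Elkies} N. Elkies, \emph{On elliptic $K$-curves}, in Modular curves and abelian varieties, Progr. Math. 224, 2004.

\bibitem{Ellenberg} J. Ellenberg, \emph{Galois representations attached to $\Q$-curves and the generalized Fermat equation $A^4+B^2=C^p$}, Amer. J. Math. 126 (2004).

\bibitem{GJ} R. Godement and H. Jacquet, \emph{Zeta functions of simple algebras}, Lecture Notes in Math. 260, 1972.

\bibitem{HKL} S. Hashimoto, T. Keller and S. Le Fourn, \emph{Rational points on $X_0(N)^*$ when $N$ is non-squarefree}, arXiv:2505.00680.

\bibitem{JK} J. Jorgenson and J. Kramer, \emph{Bounds on canonical Green's functions}, Compos. Math. 142 (2006).

\bibitem{Kato} K. Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque 295 (2004).

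\bibitem{KM} N. Katz and B. Mazur, \emph{Arithmetic moduli of elliptic curves}, Princeton University Press, 1985.

\bibitem{Lang} S. Lang, \emph{Elliptic functions}, 2nd ed., Springer, 1987.

\bibitem{LMFDB} The LMFDB Collaboration, \emph{The $L$-functions and modular forms database}, \url{https://www.lmfdb.org}.

\bibitem{MW} D. Masser and G. W\"ustholz, \emph{Estimating isogenies on elliptic curves}, Invent. Math. 100 (1990).

\bibitem{Mazur} B. Mazur, \emph{Rational isogenies of prime degree}, Invent. Math. 44 (1978).

\bibitem{Merel} L. Merel, \emph{Bornes pour la torsion des courbes elliptiques sur les corps de nombres}, Invent. Math. 124 (1996).

\bibitem{Momose} F. Momose, \emph{Rational points on the modular curves $X_0^+(N)$}, J. Math. Soc. Japan 39 (1987).

\bibitem{Mumford} D. Mumford, \emph{A remark on Mordell's conjecture}, Amer. J. Math. 87 (1965).

\bibitem{NN} F. Najman and I. Novak, \emph{Quadratic points on modular curves $X_0(N)$ for $N\leq100$}, Res. Number Theory 12 (2026); updated version arXiv:2508.14480.

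\bibitem{NV} F. Najman and B. Vukorepa, \emph{Quadratic points on bielliptic modular curves}, Math. Comp. 92 (2023); arXiv:2112.03226.

\bibitem{OS} E. Ozman and S. Siksek, \emph{Quadratic points on modular curves}, Math. Comp. 88 (2019).

\bibitem{Parent} P. Parent, \emph{Heights on squares of modular curves}, with an appendix by P. Autissier, Algebra Number Theory 12 (2018).

\bibitem{Pazuki} F. Pazuki, \emph{Modular invariants and isogenies}, Int. J. Number Theory 15 (2019).

\bibitem{PT} J. Pila and J. Tsimerman, \emph{Ax--Schanuel for the $j$-function}, Duke Math. J. 165 (2016).

\bibitem{Selberg} A. Selberg, \emph{On the estimation of Fourier coefficients of modular forms}, Proc. Sympos. Pure Math. 8 (1965).

\bibitem{Thuillier} A. Thuillier, \emph{Th\'eorie du potentiel sur les courbes en g\'eom\'etrie analytique non archim\'edienne}, thesis, Universit\'e de Rennes 1, 2005.

\bibitem{Turcas} G. C. Turcas, \emph{On Serre's uniformity question and the Bombieri--Lang conjecture}, arXiv:2612.13015.

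\bibitem{Zhang} S. Zhang, \emph{Admissible pairing on a curve}, Invent. Math. 112 (1993).

\end{thebibliography}

\end{document}
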